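\documentclass[a4paper]{elsarticle}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb K}
\newcommand{\Sg}{\mathsf{Sg}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\tu}[1]{\mathbf{#1}}

\begin{document}

\title{Weighted commutators and Pigozzi's finite basis conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated quasivariety of finite signature has a finite basis of quasi-identities whenever its relative congruence lattices are modular. This confirms a conjecture of Pigozzi. It contains the finite basis theorems of Pigozzi for relatively distributive quasivarieties and of McKenzie for residually small modular varieties. The tool is the weighted commutator of Gran, Janelidze and Ursini, adapted to quasivarieties without a zero. Weights of bounded size detect centrality, and they remain usable in an algebra that belongs to the quasivariety only locally. The proof is self-contained and gives an explicit bound on the number of variables in a basis.
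\\

\noindent AMS Math. Subj. Class.: 08C15, 08B10, 08B05, 08A30.
\end{abstract}

\maketitle

\section*{Introduction}

The identities of a finite group always follow from finitely many of them \cite{OP}. For its quasi-identities, that is, for the implications
$$s_1=t_1\ \&\ \cdots\ \&\ s_k=t_k\ \Rightarrow\ s=t$$
valid in it, the same is true exactly when its Sylow subgroups are abelian \cite{O}. Much of the general theory of finite bases looks for properties of congruence lattices that force such a conclusion. All signatures below are finite, and the background we need falls into three parts.

\subsection*{Modular varieties, and McKenzie's theorem}
K.~A.~Baker \cite{B} proved that a finite algebra in a congruence distributive variety has a finite basis of identities. R.~McKenzie \cite{M} used the commutator to extend this to congruence modular varieties with a finite bound on the size of their subdirectly irreducible members. Keeping that bound, R.~Willard \cite{W} replaced modularity by meet-semidistributivity, and K.~Kearnes, \'A.~Szendrei and Willard \cite{KSW} replaced it by the existence of a difference term.

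\subsection*{Relative congruences, and Pigozzi's conjecture}
Let $\K$ be a quasivariety. A congruence $\theta$ on an algebra $A$ is a \emph{$\K$-congruence} if $A/\theta\in\K$. These congruences form a lattice, which need not be a sublattice of the lattice of all congruences. If it is modular (distributive) for each $A\in\K$, then $\K$ is \emph{relatively modular} (\emph{relatively distributive}). The quasivariety is \emph{finitely generated} if it is generated by a finite set of finite algebras, and \emph{finitely based} if finitely many quasi-identities define it.

In 1988 D.~Pigozzi \cite{P} extended Baker's theorem to finitely generated relatively distributive quasivarieties. The corresponding extension of McKenzie's theorem is known as Pigozzi's conjecture (see \cite{MM,DMMN}):

\medskip
\noindent\emph{Every finitely generated relatively modular quasivariety is finitely based.}

\subsection*{Partial solutions}
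Kearnes and McKenzie \cite{KM} built a commutator theory for relatively modular quasivarieties, and proved the conjecture for quasivarieties of semigroups. M.~Mar\'oti and McKenzie \cite{MM} found a common generalization of the theorems of Pigozzi and Willard. The strongest general result on the conjecture known to us is that of W.~Dziobiak, Mar\'oti, McKenzie and A.~Nurakunov \cite{DMMN}. They show that a finitely generated quasivariety is finitely based if its relative congruence lattices are meet-semidistributive, and also if it is relatively modular and lies in a residually small congruence modular variety. The latter assumption is a real restriction: the variety generated by a relatively modular quasivariety need not satisfy any non-trivial congruence identity (Example \ref{example}).

\medskip

This article proves the conjecture in full (Theorem \ref{main}). Let $\K_N$ be the class of algebras whose subalgebras with at most $N$ generators belong to $\K$. It is finitely based, and we show that $\K_N=\K$ for an explicit $N$. The difficulty is that $\K_N$ is not known in advance to be relatively modular, so the commutator theory of \cite{KM} does not apply to its members.

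We get round this with an idea of M.~Gran, G.~Janelidze and A.~Ursini \cite{GJU}. Their commutator has a third argument, the \emph{weight}, which prescribes where the parameters of commutator terms are taken from. It is preserved by surjections when all three arguments are mapped together. The smallest and the largest weights give the Huq and the Smith commutators. We use the weights in between. In a finitely generated $\K$, weights of bounded size detect centrality. Computations with such weights take place in subalgebras with few generators, so they can also be carried out in any member of $\K_N$.

Sections \ref{relative} and \ref{weighted} set up the weighted commutator. For the largest weight their results belong to the theory of \cite{KM} (see also \cite{C}), and Section \ref{bounded} adapts an argument of R.~Freese and McKenzie \cite{FM}. We give the proofs so that nothing beyond elementary universal algebra has to be quoted. Section \ref{transversal} shows that the generation of a relative congruence is witnessed in a small subalgebra, provided that the congruence commutes with one of bounded index. Section \ref{local} transfers centrality to $\K_N$, and Section \ref{basis} proves the theorem. The plan of making centrality definable comes from \cite{M}, and the use of well-behaved principal congruences is related to \cite{BW,NS}. The main new step is Theorem \ref{principal}, which produces quotients that stay in $\K_N$ \emph{for the same} $N$ and so permits an argument by minimal counterexample. We end with a quantitative form of McKenzie's theorem and an example.

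\section{Relative congruences and parallelograms}\label{relative}

From now on $\K$ is a non-trivial relatively modular quasivariety, and algebras are non-empty. The equality relation is denoted by $0$, and its pairs are called \emph{trivial}. The \emph{index} of a congruence is the number of its classes. We write $\Sg(X)$ for the subalgebra generated by $X$, and $\gen{R}_A$ or $\gen R$ for the least $\K$-congruence on $A$ containing $R\subseteq A^2$. The symbol $\vee$ always denotes the join of $\K$-congruences.

Inverse images of $\K$-congruences under a homomorphism $h\colon A\to A'$ are $\K$-congruences. In particular this applies to restrictions $\theta|_C$ to subalgebras, and it gives $h\gen{R}_A\subseteq\gen{hR}_{A'}$. If $h$ is surjective, every $\K$-congruence containing its kernel is such an inverse image, and $\gen{h^{-1}\theta}_A=h^{-1}\gen{\theta}_{A'}$ for every congruence $\theta$ on $A'$.

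A congruence $\alpha$ on $A$ will also be regarded as a subalgebra of $A^2$. Its projections onto $A$ are then denoted by $\pi_1,\pi_2$, and their kernels by $\eta_1,\eta_2$. The two lemmas of this section are forms of the extension principle and of the shifting lemma of \cite{KM}.

\begin{lemma}\label{extension}
If $\alpha$ is a congruence and $\beta$ a $\K$-congruence on $A\in\K$, then $\gen{\alpha}\wedge\beta=\gen{\alpha\wedge\beta}$.
\end{lemma}
\begin{proof}
On the algebra $\alpha$ we have $\eta_1\circ\eta_2=\pi_1^{-1}\alpha$, and so $\eta_1\vee\eta_2=\pi_1^{-1}\gen\alpha$. Since $\eta_1\le\pi_1^{-1}\beta$, modularity gives
$$\pi_1^{-1}(\gen\alpha\wedge\beta)=\eta_1\vee(\eta_2\wedge\pi_1^{-1}\beta).$$
A pair in $\eta_2\wedge\pi_1^{-1}\beta$ has the form $((a,c),(b,c))$ with $(a,b)\in\alpha\wedge\beta$. Hence the right-hand side lies in $\pi_1^{-1}\gen{\alpha\wedge\beta}$. The opposite inclusion in the statement is obvious.
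\end{proof}

\begin{definition}\label{defparallel}
For elements of $A\in\K$ we write $(a,a')\parallel(b,b')$ if
$$s(a,a',b,b')=t(a,a',b,b')$$
for all terms $s,t$ such that $\K$ satisfies
\begin{equation}\label{square}
s(x,x,y,y)=t(x,x,y,y)\quad\text{and}\quad s(x,y,x,y)=t(x,y,x,y).
\end{equation}
\end{definition}

\begin{lemma}\label{shifting}
\begin{enumerate}
\item[(a)] The relation $\parallel$ is reflexive and symmetric, and $(a,a')\parallel(b,b')$ implies $(a,b)\parallel(a',b')$.
\item[(b)] If $(a,a')\parallel(b,b')$, then $\gen{(a,a')}_C=\gen{(b,b')}_C$ in every subalgebra $C$ containing the four elements. In particular, $a=a'$ if and only if $b=b'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from (\ref{square}) and its symmetries.

For (b), let $F$ be free in $\K$ on $x,x',y,y'$. Let $\alpha$, $\beta$ and $\gamma$ be the kernels of the substitutions
$$(x',y')\mapsto(x,y),\qquad (y,y')\mapsto(x,x'),\qquad y'\mapsto y,$$
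each fixing the remaining generators. These are $\K$-congruences, and $\gamma\le\alpha$. Since $x\,\beta\,y\,\gamma\,y'\,\beta\,x'$, we have
$$(x,x')\in\alpha\wedge(\beta\vee\gamma)=(\alpha\wedge\beta)\vee\gamma.$$
The homomorphism $F\to C$ sending $x,x',y,y'$ to $a,a',b,b'$ collapses $\alpha\wedge\beta$, which consists of the pairs satisfying (\ref{square}). Therefore $(a,a')\in\gen{(b,b')}_C$, and symmetry gives the rest.
\end{proof}

\section{The weighted commutator of relations}\label{weighted}

Bold letters stand for finite tuples, and $\tu a\,R\,\tu a'$ means that $(a_i,a_i')\in R$ for all $i$. A single pair is identified with the relation consisting of that pair.

\begin{definition}\label{defweighted}
(a) A pair $(p,q)$ of terms is an \emph{ideal pair} in $(\tu x,\tu x')$ if $p=q$ becomes an identity of $\K$ on substituting $\tu x$ for $\tu x'$. A \emph{commutator pair} is a pair of terms in disjoint lists of variables $\tu w,\tu x,\tu x',\tu y,\tu y'$ which is an ideal pair both in $(\tu x,\tu x')$ and in $(\tu y,\tu y')$.

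(b) Let $A$ be any algebra in the signature of $\K$, let $R,S\subseteq A^2$, and let $W\subseteq A$. A \emph{commutator value} of $R$ and $S$ over the \emph{weight} $W$ is a pair
$$\big(p(\tu e,\tu a,\tu a',\tu b,\tu b'),\ q(\tu e,\tu a,\tu a',\tu b,\tu b')\big),$$
where $(p,q)$ is a commutator pair, $\tu a\,R\,\tu a'$, $\tu b\,S\,\tu b'$, and the entries of $\tu e$ lie in $W$. If all these values are trivial, $R$ and $S$ \emph{commute over} $W$.

(c) For $A\in\K$, the \emph{weighted commutator} $[R,S]_{A\mid W}$ is the $\K$-congruence generated by these values. When $W=A$ we write $[R,S]_A$, and speak of commuting \emph{in} $A$.
\end{definition}

\begin{remark}
Let $W$ be free in $\K$ on $\tu w,\tu x,\tu y$, and let $X$ and $Y$ be free on $\tu x'$ and $\tu y'$. The commutator pairs form the kernel congruence of
$$W+X+Y\longrightarrow(W+X)\times_W(W+Y).$$
This is the morphism of \cite[Definition 2.3]{GJU}, with the zero maps $X\to W$ and $Y\to W$ replaced by $\tu x'\mapsto\tu x$ and $\tu y'\mapsto\tu y$. Thus Definition \ref{defweighted} is a non-pointed form of the weighted normal commutator, expressed by terms as in \cite[Section 7]{GJU}. For $W=A$ it is the equationally defined commutator of \cite{C}.
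\end{remark}

\begin{obs}\label{elementary}
Let $A\in\K$. The following facts are immediate from the definition.
\begin{enumerate}
\item[(a)] The weighted commutator is symmetric in $R$ and $S$, and monotone in $R$, $S$ and $W$. Every commutator value lies in each congruence containing $R$, and in each congruence containing $S$.
\item[(b)] A homomorphism $h\colon A\to A'$ in $\K$ maps the commutator values of $R,S$ over $W$ onto those of $hR,hS$ over $hW$. Hence, in analogy with \cite[Theorem 5.2]{GJU},
$$\gen{h[R,S]_{A\mid W}}_{A'}=[hR,hS]_{A'\mid hW}.$$
\end{enumerate}
\end{obs}

\begin{lemma}\label{change}
Suppose that $R$ and $S$ commute in $A\in\K$. Let $(p,q)$ be an ideal pair in $(\tu x,\tu x')$, with further variables $\tu y$. Let $\tu a\,R\,\tu a'$, and let each $(c_i,d_i)$ be trivial or belong to $S$. Then
$$\big(p(\tu c,\tu a,\tu a'),q(\tu c,\tu a,\tu a')\big)\parallel\big(p(\tu d,\tu a,\tu a'),q(\tu d,\tu a,\tu a')\big).$$
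\end{lemma}
\begin{proof}
Into terms $s,t$ satisfying (\ref{square}) substitute the four terms
$$p(\tu y,\tu x,\tu x'),\quad q(\tu y,\tu x,\tu x'),\quad p(\tu y',\tu x,\tu x'),\quad q(\tu y',\tu x,\tu x').$$
The result is an ideal pair in $(\tu x,\tu x')$ by the first identity in (\ref{square}), and in $(\tu y,\tu y')$ by the second. Wherever $c_i=d_i$, replace both $y_i$ and $y_i'$ by a weight variable. The equality to be proved now says that a commutator value of $R$ and $S$ is trivial.
\end{proof}

\begin{proposition}\label{centralizer}
For $A\in\K$ and $R\subseteq A^2$ there is a congruence $Z_A(R)$ such that a relation $S$ commutes with $R$ in $A$ if and only if $S\subseteq Z_A(R)$. In particular, $R$ and $S$ commute if and only if every pair in $R$ commutes with every pair in $S$.
\end{proposition}
\begin{proof}
Let $Z_A(R)$ consist of the pairs $(c,d)$ such that
\begin{equation}\label{termcondition}
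p(c,\tu e,\tu a,\tu a')=q(c,\tu e,\tu a,\tu a')\ \Leftrightarrow\ p(d,\tu e,\tu a,\tu a')=q(d,\tu e,\tu a,\tu a')
\end{equation}
for all $\tu e$ in $A$, all $\tu a\,R\,\tu a'$, and all pairs $(p,q)$ that are ideal in the last two lists of variables. This is an equivalence relation. It is preserved by unary polynomials, since substituting a term for the first variable of $(p,q)$ gives an ideal pair again. So it is a congruence.

If $R$ and $S$ commute, then $S\subseteq Z_A(R)$ by Lemmas \ref{change} and \ref{shifting}(b). Conversely, let $S\subseteq Z_A(R)$. The two terms of a commutator pair agree at $(\tu e,\tu a,\tu a',\tu b,\tu b)$. By (\ref{termcondition}) they continue to agree as the last tuple is changed into $\tu b'$, one entry at a time.

The last assertion follows from the first by symmetry.
\end{proof}

\begin{proposition}\label{delta}
Let $\alpha$ be a congruence on $A\in\K$. The algebra $\alpha$ has a $\K$-congruence $\Delta_\alpha$ such that $\Delta_\alpha\wedge\eta_1=\Delta_\alpha\wedge\eta_2=0$ and
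$$(c,d)\in Z_A(\alpha)\ \Leftrightarrow\ (c,c)\,\Delta_\alpha\,(d,d).$$
\end{proposition}
\begin{proof}
Let $\delta$ be the ordinary congruence on $\alpha$ generated by the pairs $((c,c),(d,d))$ with $(c,d)\in Z_A(\alpha)$, and put $\Delta_\alpha=\gen\delta$. Two $\delta$-related elements are joined by a chain of steps of the form
$$\big(g(c,\tu a),g(c,\tu a')\big)\ \longmapsto\ \big(g(d,\tu a),g(d,\tu a')\big),$$
where $g$ is a term, $\tu a\,\alpha\,\tu a'$ and $(c,d)\in Z_A(\alpha)$.

Fix $(u,u')\in\alpha$. If $s,t$ satisfy (\ref{square}), then
$$s(x_0,x_0',g(y,\tu x),g(y,\tu x')),\qquad t(x_0,x_0',g(y,\tu x),g(y,\tu x'))$$
is an ideal pair in $((x_0,\tu x),(x_0',\tu x'))$. By (\ref{termcondition}), each step therefore preserves the property of being parallel to $(u,u')$. So $(u,u')\,\delta\,(v,v')$ implies $(u,u')\parallel(v,v')$, and then $u=v$ is equivalent to $u'=v'$ by Lemma \ref{shifting}. Thus $\delta\wedge\eta_i=0$, and Lemma \ref{extension} gives $\Delta_\alpha\wedge\eta_i=0$.

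It remains to deduce (\ref{termcondition}), with $R=\alpha$, from $(c,c)\,\Delta_\alpha\,(d,d)$. For $z\in A$ put
$$\hat p(z)=\big(p(z,\tu e,\tu a,\tu a),\ p(z,\tu e,\tu a,\tu a')\big),$$
and define $\hat q(z)$ likewise. These are values at $(z,z)$ of two polynomials of the algebra $\alpha$, and they have the same first coordinate. If $\hat p(c)=\hat q(c)$, then $(\hat p(d),\hat q(d))\in\Delta_\alpha\wedge\eta_1=0$. The converse is symmetric.
\end{proof}

\begin{corollary}\label{closed}
For $A\in\K$ and $R,S\subseteq A^2$, the congruence $Z_A(R)$ is a $\K$-congruence, and $[R,S]_A=[\gen R,\gen S]_A$.
\end{corollary}
\begin{proof}
The congruence $Z_A(Z_A(R))$ contains $R$, and hence the ordinary congruence $\alpha$ generated by $R$. So $Z_A(R)=Z_A(\alpha)$, which is the inverse image of $\Delta_\alpha$ under the diagonal $A\to\alpha$. This proves the first assertion. Applying it twice, we see that $R$ and $S$ commute if and only if $\gen R$ and $\gen S$ do.

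By Observation \ref{elementary}(b), a $\K$-congruence $\theta$ contains $[R,S]_A$ exactly when the images of $R$ and $S$ commute in $A/\theta$. The second assertion follows from the previous equivalence in $A/\theta$.
\end{proof}

\section{Weights of bounded size}\label{bounded}

For the rest of the paper $\K$ is, in addition, generated by finitely many algebras with at most $m$ elements each, where $m\ge2$. Every member of $\K$ embeds in a product of these algebras, and $\K$ is locally finite.

An algebra in $\K$ is \emph{relatively subdirectly irreducible} if it has a least non-zero $\K$-congruence, its \emph{monolith}. Such an algebra embeds in one of the generating algebras, so it has at most $m$ elements. Any two distinct elements of a member of $\K$ remain distinct in some relatively subdirectly irreducible quotient.

\begin{lemma}\label{smallweights}
Two relations on $A\in\K$ commute in $A$ if and only if they commute over every weight with at most $m$ elements.
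\end{lemma}
\begin{proof}
Suppose $[R,S]_A\ne0$. Choose a surjection $h\colon A\to E$ in $\K$, with $|E|\le m$, that does not collapse it. Let $W$ contain one preimage of each element of $E$. Then $hW=hA$, so by Observation \ref{elementary}(b) the images of $[R,S]_{A\mid W}$ and $[R,S]_A$ generate the same non-zero $\K$-congruence. The converse is obvious.
\end{proof}

The next statement is the relative form of a theorem of Freese and McKenzie \cite{FM}, and we use their construction.

\begin{proposition}\label{monolith}
Let $E$ be relatively subdirectly irreducible with monolith $\mu$. Every relation on $E$ that commutes with $\mu$ commutes with itself.
\end{proposition}
\begin{proof}
Put $\nu=Z_E(\mu)$, and suppose that $[\nu,\nu]_E\ne0$. Then $\nu\neq0$, and so $\mu\le\nu$. Fix $k>2^{m^2}$, and let $P\le E^k$ consist of the tuples whose entries lie in a single $\nu$-class. Denote the projections of $P$ by $\pi_i$ and their kernels by $\eta_i$, and put
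$$\nu_i=\bigwedge_{j\ne i}\eta_j,\qquad \mu_i=\nu_i\wedge\pi_i^{-1}\mu.$$
Then $\pi_i\nu_i=\nu$ and $\mu_i\ne0$. If $\gamma\le\nu_i$ is a non-zero $\K$-congruence, then $\gamma\vee\eta_i\ge\pi_i^{-1}\mu$, whence $\mu_i\le\nu_i\wedge(\gamma\vee\eta_i)=\gamma$. In particular $\mu_i$ is an atom. Observation \ref{elementary} now gives
\begin{equation}\label{independent}
\mu_i\le[\nu_i,\nu_i]_P,\qquad [\nu_i,\nu_j]_P\le\nu_i\wedge\nu_j=0\quad(i\ne j).
\end{equation}

For $i\ge2$ put
$$\delta_i=(\mu_1\vee\mu_i)\wedge(\pi_1,\pi_i)^{-1}\Delta_\nu.$$
Take a non-trivial $(c,d)\in\mu$. Since $\mu\le Z_E(\nu)$, the congruence $\delta_i$ relates $(c,\dots,c)$ to the tuple having $d$ in positions $1,i$ and $c$ elsewhere. So $\delta_i\ne0$, while $\delta_i\wedge\mu_1=\delta_i\wedge\mu_i=0$ by Proposition \ref{delta}. Thus $\mu_1,\mu_i,\delta_i$ are three distinct atoms below an element of height two, and any two of them have that element as their join.

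The join $\theta$ of the $\delta_i$ has height at most $k-1$. The join of the $\mu_i$ has height $k$, because $\eta_i$ contains every $\mu_j$ except $\mu_i$. Hence $\mu_1\not\le\theta$, since otherwise $\theta$ would contain all the $\mu_i$.

Choose a surjection $h\colon P\to E'$ in $\K$, with $|E'|\le m$, that collapses $\theta$ but not $\mu_1$. It collapses no $\mu_i$. By (\ref{independent}), $h\nu_i$ commutes with $h\nu_j$ in $E'$ if and only if $i\ne j$. These $k$ relations on $E'$ are therefore distinct, contrary to the choice of $k$.
\end{proof}

\begin{corollary}\label{C1}
Let $A\in\K$. A pair that belongs to $[R,R]_A$ and commutes with $R$ in $A$ is trivial.
\end{corollary}
\begin{proof}
Otherwise the pair remains non-trivial under a surjection $h$ onto a relatively subdirectly irreducible algebra. Then $hR$ commutes with the monolith by Corollary \ref{closed}, and so with itself. Hence $h$ collapses $[R,R]_A$, a contradiction.
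\end{proof}

\section{Weights meeting every class of a congruence}\label{transversal}

In general, a pair may belong to $\gen R_A$ only because of elements spread all over $A$. Suppose, however, that $R$ commutes with a congruence $\kappa$. We show that these elements can then be moved into a \emph{transversal} of $\kappa$, that is, a set containing one element of each class.

\begin{theorem}\label{restriction}
Let $\kappa$ be a congruence on $A\in\K$, and let $C$ be a subalgebra meeting every $\kappa$-class. If $R\subseteq C^2$ commutes with $\kappa$ in $A$, then
$$\gen R_A|_C=\gen R_C.$$
\end{theorem}
\begin{proof}
Let $P=\kappa\cap(C\times A)$, a subalgebra of $\kappa$, with projections $\pi_1\colon P\to C$ and $\pi_2\colon P\to A$. By hypothesis $\pi_2$ is surjective. Put
$$\Delta=\Delta_\kappa|_P,\qquad\sigma=\Delta\wedge\pi_1^{-1}\gen R_C.$$
We have $\sigma\vee\eta_2=\pi_2^{-1}\rho$ for a $\K$-congruence $\rho$ on $A$. Since $\sigma\le\Delta$ and $\Delta\wedge\eta_2=0$, modularity gives $\Delta\wedge\pi_2^{-1}\rho=\sigma$.

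If $(c,d)\in R$, then $(c,c)\,\sigma\,(d,d)$ by Proposition \ref{delta}. Hence $R\subseteq\rho$, and so $\gen R_A\le\rho\wedge Z_A(\kappa)$. Now let $(c,d)\in\gen R_A|_C$. Then $((c,c),(d,d))$ belongs to $\Delta\wedge\pi_2^{-1}\rho=\sigma$, and therefore $(c,d)\in\gen R_C$. The other inclusion always holds.
\end{proof}

Let $f$ be the cardinality of the free algebra in $\K$ on $m^2+2$ generators, and put
$$\ell=m^2+2+2f^2.$$

\begin{theorem}\label{closure}
Let $\theta$ and $\kappa$ be congruences that commute in a finite algebra $A\in\K$, and let $\kappa$ have index at most $m^2$. If the restriction of $\theta$ to every subalgebra with at most $\ell$ generators is a $\K$-congruence, then so is $\theta$.
\end{theorem}
\begin{proof}
Let $(a,a')\in\gen\theta_A$. This pair commutes with $\kappa$ by Corollary \ref{closed}. Choose a transversal $T$ of $\kappa$ and put $C_0=\Sg(T,a,a')$, so that $|C_0|\le f$.

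Let $F$ be free in $\K$ on $x,x'$ and on variables $y_c$, $c\in A$. Define homomorphisms $\varphi\colon F\to A$ and $\varphi_0\colon F\to C_0$ as follows. Both send $x,x'$ to $a,a'$. Further, $\varphi(y_c)=c$, while $\varphi_0(y_c)$ is the element of $T$ in the $\kappa$-class of $c$.

Let $\chi$ be the kernel of the substitution $x'\mapsto x$ on $F$. It is a $\K$-congruence, and consists of the ideal pairs in $(x,x')$. Put $\psi=\chi\wedge\varphi^{-1}\theta$. Since $\varphi$ is surjective, Lemma \ref{extension} gives
$$(x,x')\in\chi\wedge\gen{\varphi^{-1}\theta}_F=\gen\psi_F.$$
Consequently
\begin{equation}\label{inC0}
(a,a')\in\gen{\varphi_0\psi}_{C_0}.
\end{equation}

For each of the at most $f^2$ pairs in $\varphi_0\psi$ choose a preimage $(p,q)\in\psi$, and adjoin $\varphi(p)$ and $\varphi(q)$ to $C_0$. The subalgebra $C$ so obtained has at most $\ell$ generators, and hence $\theta|_C$ is a $\K$-congruence. For each chosen pair, Lemma \ref{change} gives
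$$(\varphi(p),\varphi(q))\parallel(\varphi_0(p),\varphi_0(q)).$$
The left-hand pair lies in $\theta|_C$. By Lemma \ref{shifting}(b), so does the right-hand one. Thus $\varphi_0\psi\subseteq\theta|_C$, and (\ref{inC0}) yields $(a,a')\in\theta$.
\end{proof}

\section{Centrality in algebras that are locally in $\K$}\label{local}

Let $r\ge2$ bound the arities of the basic operations, and put
\begin{equation}\label{constants}
n=\max\{m^3+9,\ 2r,\ \ell\},\qquad N=n+m^2+2.
\end{equation}
The following notation is in force in this section:
\begin{itemize}
\item $B$ is a member of $\K_N$, so its subalgebras with at most $N$ generators are in $\K$;
\item a subalgebra of $B$ is \emph{small} if it has at most $n$ generators;
\item a binary relation on $B$ is \emph{locally closed} if its restriction to every small subalgebra is a $\K$-congruence;
\item $\Phi$ is the intersection of all congruences on $B$ of index at most $m$.
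\end{itemize}
Intersections of locally closed relations are locally closed. Since $n\ge2r\ge4$, every locally closed relation is a congruence.

\begin{definition}
For $R,S\subseteq B^2$ we write $R\perp S$ if each pair in $R$ commutes with each pair in $S$ over every weight $W\subseteq B$ with $|W|\le m$. The largest $S$ with $R\perp S$ is denoted by $R^\perp$.
\end{definition}

The relation $\perp$ is symmetric. It will take the place of centrality in $B$.

\begin{proposition}\label{perp}
\begin{enumerate}
\item[(a)] If $R\perp S$ and a subalgebra $C\le B$ is in $\K$, then $R|_C$ and $S|_C$ commute in $C$.
\item[(b)] Every relation of the form $R^\perp$ is locally closed.
\item[(c)] If $C$ is small and $(u',v')\in\gen{(u,v)}_C$, then $(u,v)^\perp\subseteq(u',v')^\perp$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) follows from Lemma \ref{smallweights} and Proposition \ref{centralizer}.

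For (b) we may assume that $R$ is a single pair $(a,b)$. Let $C$ be small. For $|W|\le m$ the algebra $C_W=\Sg(C,a,b,W)$ is in $\K$, and by (a)
$$(a,b)^\perp|_C=\bigcap_{|W|\le m}Z_{C_W}((a,b))|_C.$$
This is a $\K$-congruence by Corollary \ref{closed}.

For (c), the locally closed relation $(u,v)^{\perp\perp}$ contains $(u,v)$, and hence also $(u',v')$.
\end{proof}

The pigeonhole argument in the next lemma goes back to \cite{B}.

\begin{lemma}\label{refine}
Let $(u,v)$ be a non-trivial pair in a subalgebra $C\le B$ with at most $m+6$ generators, and let $c_0,\dots,c_m\in B$. There are a small subalgebra $D\ge C$ and a non-trivial pair $(u',v')\in\gen{(u,v)}_D$ such that $(u',v')\perp(c_i,c_j)$ for some $i<j$.
\end{lemma}
\begin{proof}
Begin with $D=\Sg(C,c_0,\dots,c_m)$ and $(u',v')=(u,v)$, and go once through the pairs $i<j$. If $(u',v')\perp(c_i,c_j)$, stop. Otherwise these two pairs have a non-trivial commutator value over some weight $W$ with $|W|\le m$. Replace $D$ by $\Sg(D,W)$, and $(u',v')$ by that value. The number of generators never exceeds
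$$2m+7+m\binom{m+1}{2}\le m^3+9,$$
so $D$ remains small. By Observation \ref{elementary}(a), the current pair lies in $\gen{(u,v)}_D$, and also in $\gen{(c_i,c_j)}_D$ for all $i<j$ treated so far.

Suppose that we never stop. Take a homomorphism from the final $D$ to a member of $\K$ with at most $m$ elements which separates $u'$ from $v'$. It separates $c_i$ from $c_j$ for all $i<j$, which is impossible.
\end{proof}

\begin{theorem}\label{residual}
$\Phi\perp\Phi$.
\end{theorem}
\begin{proof}
Suppose not. Then there is a relation $R\subseteq\Phi$, with at most two pairs, on a small subalgebra $C$ such that $[R,R]_C\ne0$.

Call a pair $(u,v)$ \emph{active} if there are a small subalgebra $C$, containing $u$, $v$ and the entries of $R$, and a surjection $h\colon C\to E$ onto a relatively subdirectly irreducible algebra, such that
$$h(u)\ne h(v)\quad\text{and}\quad[hR,hR]_E\ne0.$$
We can always take $C$ to have at most $m+6$ generators, by retaining only $u$, $v$, the entries of $R$, and one preimage of each element of $E$. By Observation \ref{elementary}(b), every non-trivial pair in $[R,R]_D$, with $D$ small, is active. In particular, active pairs exist.

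Let $(u,v)$ be active, with $C$, $h$ and $E$ chosen as above, and let $\mu$ be the monolith of $E$. By Proposition \ref{monolith} we have $[\mu,hR]_E\ne0$, so $[\mu,hR]_E\ge\mu$. Put
$$\gamma_1=[(u,v),R]_C,\qquad\gamma_2=[\gamma_1,R]_C.$$
Since $\gen{(h(u),h(v))}\ge\mu$, Observation \ref{elementary} and Corollary \ref{closed} give first $\gen{h\gamma_1}\ge\mu$ and then $\gen{h\gamma_2}\ge\mu$. From $\gamma_1\ne0$ and Proposition \ref{perp}(a) we get
\begin{equation}\label{notcentral}
R\not\subseteq(u,v)^\perp.
\end{equation}
From $\gamma_1\le\gen{(u,v)}_C\wedge\gen R_C$ we get
$$0\ne\gamma_2\le\gen{(u,v)}_C\wedge[R,R]_C.$$
Given $c_0,\dots,c_m\in B$, apply Lemma \ref{refine} to a non-trivial pair in $\gamma_2$. The resulting pair $(u',v')$ lies in $\gen{(u,v)}_D\wedge[R,R]_D$. So it is active, and by Proposition \ref{perp}(c) the congruence $(u',v')^\perp$ contains $(u,v)^\perp$ as well as some $(c_i,c_j)$ with $i<j$.

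Now let $X\subseteq B$ be finite. Choose an active pair $(u,v)$ for which as few classes of $(u,v)^\perp$ as possible meet $X$. By the previous paragraph there are at most $m$ such classes. In view of (\ref{notcentral}), the set
$$\{\theta\mid\theta\text{ is a congruence on }B,\ R\not\subseteq\theta,\text{ at most $m$ classes of $\theta$ meet }X\}$$
is non-empty. These sets are closed in the compact space $\{0,1\}^{B^2}$, and they decrease as $X$ grows. A congruence belonging to all of them has index at most $m$ and does not contain $R$. This contradicts $R\subseteq\Phi$.
\end{proof}

\begin{corollary}\label{index}
If $B$ is finitely generated and has more than one element, then $(u,v)^\perp$ has index at most $m$ for some non-trivial pair $(u,v)$.
\end{corollary}
\begin{proof}
Since the signature is finite, $B$ has only finitely many congruences of index at most $m$. Hence $\Phi$ has finite index. There is a non-trivial pair $(u,v)$ with $\Phi\subseteq(u,v)^\perp$: take it in $\Phi$ if $\Phi\ne0$, and arbitrarily otherwise.

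We may therefore choose a non-trivial pair $(u,v)$ for which the index of $(u,v)^\perp$ is finite and minimal. If there were $m+1$ pairwise inequivalent elements, Lemma \ref{refine} and Proposition \ref{perp}(c) would give a pair with a smaller index.
\end{proof}

The quotient of $B$ by a locally closed congruence is in $\K_n$, but there is no evident reason for it to be in $\K_N$. The results of Section \ref{transversal} remove this loss for the congruences that we need.

\begin{theorem}\label{principal}
Let $\kappa$ be a congruence on $B$ of index at most $m^2$, with a transversal $T$, and let $(u,v)\perp\kappa$. Then
$$\xi=\{(a,b)\in B^2\mid(a,b)\in\gen{(u,v)}_{\Sg(T,u,v,a,b)}\}$$
is a congruence containing $(u,v)$. Moreover, $\xi\perp\kappa$ and $B/\xi\in\K_N$.
\end{theorem}
\begin{proof}
Clearly $(u,v)\in\xi$. The algebras $\Sg(T,u,v,a,b)$ are small, so $\xi\perp\kappa$ by Proposition \ref{perp}(c).

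Let $C$ be small and put $A=\Sg(C,T,u,v)$, which is in $\K$ by (\ref{constants}). The pair $(u,v)$ commutes with $\kappa|_A$ in $A$. Theorem \ref{restriction}, applied to each subalgebra $\Sg(T,u,v,a,b)$ of $A$, shows that $\xi|_A=\gen{(u,v)}_A$. Hence $\xi|_C$ is a $\K$-congruence. So $\xi$ is locally closed, and in particular it is a congruence.

Finally, let $A'$ be any subalgebra of $B$ with at most $N$ generators; it need not contain $T$, $u$ or $v$. It is a finite member of $\K$. The congruences $\xi|_{A'}$ and $\kappa|_{A'}$ commute in $A'$ by Proposition \ref{perp}(a), and the second has index at most $m^2$. Since $\ell\le n$, Theorem \ref{closure} shows that $\xi|_{A'}$ is a $\K$-congruence. Every subalgebra of $B/\xi$ with at most $N$ generators is the image of such an $A'$, and therefore belongs to $\K$.
\end{proof}

\section{The finite basis theorem}\label{basis}

We keep $N$ as in (\ref{constants}). The first lemma is standard.

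\begin{lemma}\label{KN}
The class $\K_N$ is defined by finitely many quasi-identities in $N$ variables.
\end{lemma}
\begin{proof}
Let $F$ be free in $\K$ on $N$ generators. It is finite. Represent each of its elements by a term, and its generators by variables. Take the identities expressing the operation tables of $F$. For every $R\subseteq F^2$ and every $(s,t)\in\gen R_F$, add the quasi-identity with premises $R$ and conclusion $s=t$. An algebra satisfies this finite list exactly when every assignment of the $N$ generators extends to a homomorphism from $F$ whose kernel is a $\K$-congruence.
\end{proof}

\begin{lemma}\label{minimal}
If $\K_N\ne\K$, there is a finitely generated $B\in\K_N\setminus\K$ such that $B/\xi\in\K$ for every non-zero congruence $\xi$ with $B/\xi\in\K_N$.
\end{lemma}
\begin{proof}
A quasi-identity involves finitely many variables, so there is a finitely generated $B_0\in\K_N\setminus\K$. Consider the congruences $\psi$ with $B_0/\psi\in\K_N\setminus\K$. If $\psi$ is the union of a non-empty chain of them, then $B_0/\psi\in\K_N$ by Lemma \ref{KN}.

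Suppose that $B_0/\psi\in\K$. Then it is finite. A congruence of finite index on a finitely generated algebra of finite signature is finitely generated, so $\psi$ is a member of the chain, which is absurd. Zorn's lemma therefore provides a maximal $\psi$, and we take $B=B_0/\psi$.
\end{proof}

\begin{theorem}\label{main}
Every finitely generated relatively modular quasivariety $\K$ of finite signature is finitely based. More precisely, $\K=\K_N$ for the number $N$ in $(\ref{constants})$.
\end{theorem}
\begin{proof}
The trivial quasivariety is defined by $x=y$, so our standing assumptions apply. Suppose that $\K_N\ne\K$, and take $B$ as in Lemma \ref{minimal}. Let $\Theta$ be the least $\K$-congruence on $B$. It is non-zero, and we fix a non-trivial pair $(a,b)\in\Theta$. It is an intersection of congruences of index at most $m$, so $\Phi\le\Theta$.

Whenever the pair $(u,v)$ in Theorem \ref{principal} is non-trivial, the choice of $B$ gives $B/\xi\in\K$, and hence $\Theta\le\xi$. We record the consequences:

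\begin{itemize}
\item[$(*)$] If $\kappa$ is a congruence of index at most $m^2$ with a transversal $T$, and $(u,v)\perp\kappa$ with $u\ne v$, then $\Theta\perp\kappa$, and $(a,b)\in\gen{(u,v)}_C$ for every small subalgebra $C$ containing $T,u,v,a,b$.
\end{itemize}

By Corollary \ref{index} and $(*)$, there is a congruence $\nu$ of index at most $m$ with $\Theta\perp\nu$. We shall prove that $\nu\perp\nu$. Let $\kappa_1,\dots,\kappa_k$ be all the congruences on $B$ of index at most $m$, and put
$$\alpha_i=\nu\wedge\kappa_1\wedge\dots\wedge\kappa_i\qquad(0\le i\le k).$$
Then $\alpha_0=\nu$, while $\alpha_k=\Phi\le\Theta$, so that $\alpha_k\perp\nu$. Assume that $\alpha_i\perp\nu$ for some $i\ge1$, and put $\kappa=\nu\wedge\kappa_i$. This congruence has index at most $m^2$, and $\alpha_{i-1}\wedge\kappa=\alpha_i$.

We first show that $\alpha_{i-1}\perp\kappa$. Let $(u,v)$ be a commutator value of a pair in $\alpha_{i-1}$ and a pair in $\kappa$, over a weight with at most $m$ elements. Let $C$ be generated by the two pairs and the weight. Then $(u,v)\in[\nu|_C,\nu|_C]_C$. By Observation \ref{elementary}(a) we also have $(u,v)\in\alpha_i$, so $(u,v)$ commutes with $\nu|_C$ in $C$. Corollary \ref{C1} gives $u=v$.

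We next show that $\alpha_{i-1}\perp\nu$. Otherwise there is a non-trivial commutator value $(u,v)$ of a pair in $\alpha_{i-1}$ and a pair in $\nu$, over a weight with at most $m$ elements. Let $C$ be generated by the two pairs, the weight, a transversal of $\kappa$, and $a,b$. It has at most $m^2+m+6$ generators, so it is small. As $(u,v)\in\alpha_{i-1}$, we have $(u,v)\perp\kappa$, and $(*)$ gives
$$(a,b)\in\gen{(u,v)}_C\le[\nu|_C,\nu|_C]_C.$$
But $(a,b)$ commutes with $\nu|_C$ in $C$, since $\Theta\perp\nu$. Corollary \ref{C1} gives $a=b$, a contradiction. By downward induction on $i$ we conclude that $\nu\perp\nu$.

Suppose now that a $\nu$-class contains distinct elements $c_0,\dots,c_m$. Let $C$ be the small subalgebra generated by them, a transversal of $\nu$, and $a,b$. By $(*)$ with $\kappa=\nu$, we have $(a,b)\in\gen{(c_i,c_j)}_C$ for all $i<j$. Some homomorphism from $C$ to a member of $\K$ with at most $m$ elements separates $a$ from $b$. It would have to be injective on $c_0,\dots,c_m$, which is impossible.

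Thus $\nu$ has at most $m$ classes, each with at most $m$ elements. So $|B|\le m^2\le N$, and $B\in\K_N$ implies $B\in\K$. This contradiction proves that $\K=\K_N$, and Lemma \ref{KN} supplies the finite basis.
\end{proof}

\begin{remark}
The number $N$ and the list in Lemma \ref{KN} can be computed from the operation tables of the generating algebras. So the proof also constructs a basis.
\end{remark}

\section{The case of varieties}\label{varieties}

When $\K$ is a variety, Theorem \ref{main} is McKenzie's theorem \cite{M}. In this case our proof gives a polynomial bound.

\begin{corollary}
Let $\mathbb V$ be a congruence modular variety of finite signature. Suppose that its operations have arity at most $r$ and its subdirectly irreducible members have at most $m$ elements, where $m,r\ge2$. Then $\mathbb V$ is defined by finitely many identities in
$$\max\{m^3+9,\ 2r\}+m^2+2$$
variables.
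\end{corollary}
\begin{proof}
As a quasivariety, $\mathbb V$ is generated by its finitely many subdirectly irreducible members. The inequality $\ell\le n$ was used only in the last paragraph of the proof of Theorem \ref{principal}. It is not needed here, because every congruence on a member of $\mathbb V$ is a $\mathbb V$-congruence. For the same reason, only the identities in Lemma \ref{KN} are needed.
\end{proof}

The final example shows how little relative modularity says about the variety generated by $\K$. It explains why the arguments above use pairs of terms and the relation $\parallel$, where the proofs for varieties use a difference term.

\begin{example}\label{example}
Let $\K$ be generated by the set $\mathbb F_2\times\mathbb F_2$ with the operations
$$e_1(x)=(x_1,0),\qquad e_2(x)=(x_2,0),\qquad x\oplus y=(x_1+y_1,0).$$
Up to isomorphism, the members of $\K$ are the sets $A$ with
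$$V\times0\subseteq A\subseteq V\times V$$
for a vector space $V$ over $\mathbb F_2$, with operations given by the same formulas. They satisfy
$$e_1(x)=e_1(y)\ \&\ e_2(x)=e_2(y)\ \Rightarrow\ x=y.$$
So a $\K$-congruence on $A$ is determined by its restriction to $V\times0$, which is congruence modulo a subspace $U$. Every subspace occurs, by way of the homomorphism $A\to V/U\times V/U$. The $\K$-congruences on $A$ thus form the subspace lattice of $V$. This lattice is modular, and it is not meet-semidistributive when $\dim V\ge2$.

On the other hand, collapsing $V\times0$ to a point gives a quotient of $A$ in which all operations are constant. Every equivalence relation on it is a congruence, and such quotients can be arbitrarily large. Hence the variety generated by $\K$ satisfies no non-trivial congruence identity and has no difference term. Theorem \ref{main} applies to $\K$, although $\K$ falls under neither of the two cases of \cite{DMMN} recalled in the Introduction.
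\end{example}

\end{document}
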